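\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Sharp Fluctuations for IDLA on the Supercritical Percolation Cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}

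\begin{abstract}
We determine the order of the fluctuations of internal diffusion limited aggregation (IDLA) on the infinite cluster of Bernoulli bond percolation on $\Z^d$, for all $d\ge2$ and $p_c<p<1$. Almost surely, for all large $R$, the aggregate whose volume is that of a ball of radius $R$ has inner error of order $(\log R)^{(2d-1)/(2d-2)}$ and outer error of order $\log R$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and discussion}

IDLA grows a random set in a graph with a marked vertex. Particles leave the marked vertex one after another. Each performs a simple random walk until it stands on an unoccupied vertex, and settles there. We write $\cI(n)$ for the set occupied by the first $n$ particles.

The model belongs to a family defined by Diaconis and Fulton \cite{DF}. On $\Z^d$ its limit shape is a Euclidean ball, by Lawler, Bramson and Griffeath \cite{LBG}. Asselah and Gaudilli\`ere \cite{AG1,AG2} and Jerison, Levine and Sheffield \cite{JLS1,JLS2} showed that at radius $R$ the error is $O(\log R)$ for $d=2$ and $O(\sqrt{\log R})$ for $d\ge3$. On the supercritical percolation cluster, Shellef \cite{Sh} proved that the aggregate contains the ball of radius $(1-\epsilon)R$. Duminil-Copin, Lucas, Yadin and Yehudayoff \cite{DLYY} then proved that it lies in the ball of radius $(1+\epsilon)R$. Thus both errors are $o(R)$. To our knowledge no rate has been obtained before.

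A rough calculation shows that the lattice rates cannot survive. By prescribing a small multiple of $\log R$ edges, we can seal off a cube of volume about $(\log R)^{d/(d-1)}$ and attach it to the cluster by a single path of length about $\log R$. Such traps occur near every large sphere of radius $R$. The particles spend a total time of order $h^2$ at a typical vertex at depth $h$ in the aggregate, so about $h^2/\log R$ of them get through the path of a trap at that depth. The trap should therefore stay unfilled until $h^2$ is of order $(\log R)^{1+d/(d-1)}$.

Our main theorem says that this calculation gives the true inner error, and that the outer error is of the smaller order $\log R$. The starting point is the quantitative homogenization theory of \cite{AD,Da,DG}. Its estimates have stretched exponential tails with an unspecified exponent, which is too weak to identify a power of $\log R$. Much of our work goes into proving a hitting estimate and an approximate mean value property with exponential tails.

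\subsection{Setting and statement}

Fix $d\ge2$ and $p_c(\Z^d)<p<1$. Let $\PP$ be the law of the percolation configuration $\omega$, let $\Gamma$ be the infinite cluster, and put $\theta=\PP(0\in\Gamma)$. As in \cite{Sh}, $\bb_r(x)$ is the open Euclidean ball and $B_r(x)=\Gamma\cap\bb_r(x)$, and we omit the center when it is $0$. On the event $0\in\Gamma$, run IDLA on $\Gamma$ from $0$ and define
\[
\delta_I(R)=R-\min\{|x|:x\in\Gamma\setminus\cI(|B_R|)\},\qquad
\delta_O(R)=\max\{|x|:x\in\cI(|B_R|)\}-R .
\]

\begin{thm}\label{thm:main}
Let $\kappa=\frac{2d-1}{2d-2}$. There are constants $0<c<C<\infty$, depending only on $d$ and $p$, such that almost surely on $\{0\in\Gamma\}$, for all large enough $R$,
\[
c(\log R)^{\kappa}\le\delta_I(R)\le C(\log R)^{\kappa},\qquad
c\log R\le\delta_O(R)\le C\log R .
\]
\end{thm}

By monotonicity we may take $R$ to be an integer. We write $\ell=\log R$ throughout. The proof uses the following known facts about $\Gamma$.
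\begin{enumerate}
\item Local connectivity, as stated in \ref{sub:conn}.
\item Heat kernel estimates, as stated in \ref{sub:heat}.
\item Regularity of harmonic functions, as stated in \ref{sub:harm}.
\end{enumerate}

The aggregate does not depend on the holding times of the walk. We use the walk $X_t$ that crosses each open edge at rate one, with laws $P_x$ and transition probabilities $p_t(x,y)$. Its generator is $\cL u(x)=\sum_y(u(y)-u(x))$, summed over open edges $\{x,y\}$. Its Dirichlet form is $\cE(u,v)=\sum_{e\text{ open}}\nabla_eu\,\nabla_ev$, and $\cE(u)=\cE(u,u)$. We put $(u,v)=\sum_\Gamma uv$ and $\langle x\rangle=1+|x|$, and identify an edge with one of its endpoints when measuring distances. The Green function $G_U(x,y)$ is the expected time spent at $y$ before leaving $U$, and $g_\lambda(x,y)=\int_0^\infty e^{-\lambda t}p_t(x,y)\,dt$. Both are symmetric. Both have gradient at most $1$ on open edges, because the total current out of any superlevel set is at most $1$.

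The constants $c,C$ are deterministic and may change from line to line. Radii and centers are rounded to integers and lattice points where needed. A family of random variables has \emph{stretched exponential tails} if $\PP(Z>t)\le C\exp(-t^c)$ uniformly over the family.

\subsection{Outline}

The rest of this section records the three facts above. In section \ref{sec:pointwise} we derive, from an isoperimetric inequality, bounds on Green functions and hitting probabilities which fail at scale $r$ with probability $e^{-cr}$. The exponent $\kappa$ appears in Lemma \ref{lem:green}. In section \ref{sec:mean} we prove the mean value property. We first do so in a typical environment, and then couple an unlikely environment to a typical one. Section \ref{sec:upper} contains the two upper bounds. There we follow the scheme of \cite{AG2}: count the particles that reach a small ball, then release them. Section \ref{sec:lower} contains the two lower bounds.

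\begin{rem}
We do not determine whether $\delta_I(R)/\ell^\kappa$ and $\delta_O(R)/\ell$ converge. The hypothesis $p<1$ is necessary, since the lower bound on $\delta_I$ is false on $\Z^d$.
\end{rem}

\subsection{Local connectivity}\label{sub:conn}

A vertex is \emph{$n$-large} if its open cluster has diameter at least $n$. We call the scale $n$ \emph{good at $x$} if every lattice cube of side $n$ in $\bb_{10dn}(x)$ contains a $2n$-large vertex, and any two $n$-large vertices in $\bb_{10dn}(x)$ are joined by an open path of length at most $C_0n$. For a suitable $C_0$, it is a standard consequence of \cite[Chapters 7 and 8]{Gr} and \cite[Theorem 1.1]{AP} that
\begin{equation}\label{eq:good}
\PP(n\text{ is not good at }x)+\PP(x\text{ is $n$-large},\ x\notin\Gamma)\le Ce^{-cn}.
\end{equation}
In particular the variables $\one_\Gamma(x)$ have summable covariances, so
\begin{equation}\label{eq:dens}
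\Var\sum_{x\in\Gamma}\psi(x)\le C\sum_{x\in\Z^d}\psi(x)^2 .
\end{equation}

Tile $\Z^d$ by the \emph{blocks} $x+[0,m_0)^d$, $x\in m_0\Z^d$. A block is good if $m_0$ is good at $x$, and bad otherwise. Blocks are $*$-adjacent if they touch. Let $E(x,n)$ be the event that $n$ is not good at $x$, or that some $*$-connected set of $n$ blocks, all within $2n$ blocks of $x$, has at least half of its blocks bad. We fix $m_0$ so large that the Peierls count gives $\PP(E(x,n))\le Ce^{-cn}$. This event is determined by the edges in $\bb_{Cn}(x)$.

Let $\cR(x)$ be the least $k\ge1$ such that no $E(x,n)$ with $n\ge k$ occurs. Define $\cR_m(x)\le m+1$ in the same way, using only $k\le n\le m$. Passing from each scale to the next shows that if $\cR_m(x)\le n\le m$, then every $n$-large vertex of $\bb_{10dn}(x)$ is $m$-large. If $n\ge\cR(x)$, every such vertex is in $\Gamma$.

\subsection{Heat kernel estimates}\label{sub:heat}

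We use Theorems 1 and 3 of Dario and Gu \cite{DG}. There is a $\sigma>0$ with the following property, where $\bar p_t$ is the heat kernel of $\sigma\Delta$ on $\mathbb R^d$. For each $\delta>0$ there are variables $\mathcal T(x)$ with stretched exponential tails such that for $x,y\in\Gamma$ and $t\ge\mathcal T(x)\vee|x-y|$,
\begin{equation}\label{eq:lclt}
|p_t(x,y)-\theta^{-1}\bar p_t(x-y)|\le Ct^{-(d+1)/2+\delta}e^{-|x-y|^2/Ct}.
\end{equation}
There are also variables $\mathcal M(x)$ with stretched exponential tails such that for $n\ge\mathcal M(x)$, $y\in\Gamma$ and $t\ge4n^2\vee|x-y|$,
\begin{equation}\label{eq:gradp}
\Bigl(n^{-d}\sum_{e\subset B_n(x)}|\nabla_ep_t(\cdot,y)|^2\Bigr)^{1/2}\le Ct^{-(d+1)/2}e^{-|x-y|^2/Ct},
\end{equation}
where the sum is over open edges. For short times we have the deterministic bound \cite{Dav}
\begin{equation}\label{eq:cv}
p_t(x,y)\le Ce^{-c|x-y|}\qquad(t\le2|x-y|).
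\end{equation}

\subsection{Harmonic functions}\label{sub:harm}

Let $\mathcal A_0$ be the constants. Let $\mathcal A_1$ be the space of harmonic functions on $\Gamma$ of subquadratic growth. Its elements are the functions $a+\nu\cdot x+\chi_\nu(x)$, where $\chi$ is the corrector, normalized by $\chi(0)=0$ when $0\in\Gamma$. Write $\|u\|_A$ for the root mean square of $u$ on $A$. By Armstrong and Dario \cite[Theorem 2(iii)]{AD} there is a variable $\mathcal X$ with a stretched exponential tail such that, for $k\in\{0,1\}$ and every $u$ harmonic in $B_r$, some $\psi\in\mathcal A_k$ satisfies
\begin{equation}\label{eq:AD}
\|u-\psi\|_{B_s}\le C(s/r)^{k+1}\|u\|_{B_r}\qquad(\mathcal X\le s\le r/2).
\end{equation}
By Dario \cite[Theorem 1]{Da},
\begin{equation}\label{eq:corr}
\EE\bigl[|\chi_\nu(x)|^4;\ 0,x\in\Gamma\bigr]\le C|\nu|^4\log^2(2+|x|).
\end{equation}

Let $[x]$ be the vertex of $\Gamma$ nearest to $x$, with ties broken in a fixed way.

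\begin{lem}\label{lem:Z}
There are variables $\cZ(x)\ge\cR(x)$ with stretched exponential tails such that the following hold for all $0<\lambda\le1$.
\begin{enumerate}
\item[(a)] If $x,x'$ are lattice neighbors and $y\in\Gamma$, then $|g_\lambda([x],y)-g_\lambda([x'],y)|\le\cZ(x)\langle x-y\rangle^{1-d}$.
\item[(b)] If $n\ge\cZ(x)$ and $r\ge n^{2d}$, then $\sum_{e\subset B_n(x)}\sum_{y\in B_r(x)}|\nabla_eg_\lambda(\cdot,y)|\le Cn^dr$, where $e$ ranges over open edges.
\item[(c)] If $x\in\Gamma$, then $\sum_yg_\lambda(x,y)^2\le\cZ(x)/\lambda$.
\item[(d)] If $|H|\le1$ and $H$ is harmonic for $\omega$ in $\bb_r(x)$, then $|\nabla_eH|\le\cZ(x)/r$ on the open edges at $x$.
\end{enumerate}
\end{lem}

\begin{proof}
Integrate \eqref{eq:gradp} and \eqref{eq:cv} in time. For $n\ge\mathcal M(x)$ and $|x-y|\ge4n^2$, the left side of \eqref{eq:gradp} with $g_\lambda$ in place of $p_t$ is then at most $C|x-y|^{1-d}$. For closer $y$ we use $|\nabla g_\lambda|\le1$. This gives (b). It also gives (a), since $[x]$ and $[x']$ are joined by a path of length $C\cR(x)$ near $x$. The sum in (c) equals $\int te^{-\lambda t}p_t(x,x)\,dt$, which is bounded by \eqref{eq:lclt}. For $x\in\Gamma$, (d) is \eqref{eq:AD} with $k=0$, centered at $x$. For $x\notin\Gamma$, $H$ is constant on the cluster of $x$ once $r>\cR(x)$.
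\end{proof}

\section{Pointwise bounds above the logarithmic scale}\label{sec:pointwise}

\subsection{Isoperimetry}

For a finite set $S$ put $\|S\|=|S|^{1-1/d}+\diam S$. A subgraph of $\Z^d$ is \emph{regular at $z$ at scale $t$} if
\begin{itemize}
\item every finite connected $S\ni z$ with $\|S\|\ge t$ has at least $c_0|S|^{1-1/d}$ boundary edges, and
\item a path of length at most $Ct$ joins $z$ to a vertex at distance at least $t$.
\end{itemize}

In section \ref{sec:lower} we will need regularity after a modification of $\omega$. A \emph{tube} $F$ is a translate of $[0,\infty)\times[0,n)^{d-1}$, or of its image under a lattice symmetry, which is a union of blocks and whose width $n$ exceeds a large constant. Its \emph{shell} is the set of vertices at $\ell^\infty$-distance one from $F$. The graph $\omega^F$ is obtained by deleting $F$ and opening all edges between shell vertices. The next lemma is a variant of the inequalities in \cite{Ba,BBHK,Pe}.

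\begin{lem}\label{lem:iso}
For a suitable $c_0$, $\Gamma$ is regular at each $z\in\Gamma$ at all scales $t\ge C\cR(z)$. The graph $\omega^F$ is regular at each shell vertex $z$ at all scales $t\ge C(\cR(z)+n)$. The constants do not depend on $F$.
\end{lem}

\begin{proof}
The required path exists because the scale $t$ is good at $z$, or, in the second case, because the shell is open. For the first condition we treat both cases together, allowing $F=\emptyset$.

Let $\hat S$ be the set of blocks that meet $S$. Let $\Sigma$ be the set of blocks outside $F\cup\hat S$ that share a face with a block of $\hat S$ and are joined to infinity in the complement of $F\cup\hat S$. Any cycle of blocks outside $F$ can be translated past the base of $F$ without meeting $F$. So the cycle space of the complement of $F$ is generated by squares, and $\Sigma$ is $*$-connected by \cite[Lemma 2]{Ti}.

On every coordinate line through a block of $\hat S$, one of the two rays from that block avoids $F$, and hence meets $\Sigma$. Thus $|\Sigma|$ is at least the size of each coordinate projection of $\hat S$. By the Loomis--Whitney inequality and the connectedness of $\hat S$, we get $|\Sigma|\ge c\|S\|$, and $\Sigma$ lies within $2|\Sigma|$ blocks of $z$. Hence $|\Sigma|\ge\cR(z)$, and at least half of the blocks of $\Sigma$ are good.

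It remains to find a boundary edge of $S$ within bounded distance of each good $Q\in\Sigma$. Take a $2m_0$-large vertex $y\in Q$, so $y\notin S$, and a vertex $x\in S$ in an adjacent block. If $x$ is $m_0$-large in $\omega$, an $\omega$-open path of bounded length joins $x$ to $y$. If this path meets $F$, reroute it along the shell between its first and last visits to the shell. The length stays bounded because $F$ is wide. If $x$ is not $m_0$-large in $\omega$, then $S$ contains a shell vertex $x'$ within distance $m_0+1$ of $x$. Since $Q$ is good, $y$ is joined in $\omega$ by a path of bounded length to a nearby block of $F$. Follow this path to the shell, and then the shell to $x'$. In both cases a path of bounded length in $\omega^F$ joins $y$ to $S$, and it contains a boundary edge.
\end{proof}

\subsection{Subharmonic functions and the Green function}

For $w$ arbitrary and $\eta$ finitely supported we have the identity
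\begin{equation}\label{eq:cacc}
\cE(\eta w)=\cE(w,\eta^2w)+\sum_{\{x,y\}\text{ open}}w(x)w(y)(\eta(x)-\eta(y))^2 .
\end{equation}
If $w\cL w\ge0$ on the support of $\eta$, the first term on the right is nonpositive. This is the Caccioppoli inequality. The next proof is De Giorgi's iteration, applied only to sets containing a given vertex.

\begin{lem}\label{lem:lmp}
There is an $\epsilon_0>0$ with the following property. Suppose that a graph is regular at $y$ at scale $r/4$, that $u$ is subharmonic in $\bb_r(y)$, and that $u>0$ at no more than $\epsilon_0r^d$ vertices of this ball. Then $u(y)\le\frac12\max_{\bb_{r+1}(y)}u_+$. In particular, if $|S|\le\epsilon_0r^d$, the walk from $y$ stays in $S$ up to and including its exit from $\bb_r(y)$ with probability at most $1/2$.
\end{lem}

\begin{proof}
We may assume that $r$ is large, $u\le1$ and $u(y)>1/2$. Put $\lambda_j=(1-2^{-j})/2$ and $r_j=(1+2^{-j})r/2$. Let $S_j$ be the component of $y$ in $\{u>\lambda_j\}\cap\bb_{r_j}(y)$. By the maximum principle $\diam S_j\ge r/4$.

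Let $\eta$ be a cutoff equal to $1$ on $\bb_{r_{j+1}}(y)$ and to $0$ off $\bb_{r_j}(y)$, and let $f=\eta\one_{S_j}(u-\lambda_j)_+$. By \eqref{eq:cacc}, $\cE(f)\le C4^jr^{-2}|S_j|$, so $\sum|\nabla f|\le C2^j|S_j|/r$. For $0<\mu<2^{-j-2}$, the component of $y$ in $\{f>\mu\}$ contains $S_{j+1}$. The coarea formula now gives
\[
|S_{j+1}|^{1-1/d}\le C4^j|S_j|/r .
\]
So $a_j=|S_j|/r^d$ satisfies $a_{j+1}\le(C4^ja_j)^{d/(d-1)}$, and tends to $0$ if $a_0\le\epsilon_0$ is small. This contradicts $y\in S_j$. The last assertion follows by taking for $u$ the probability in question, as a function of the starting point.
\end{proof}

\begin{cor}\label{cor:mvi}
Suppose that $\cR\le t$ on $\bb_r(x)$, where $t\log r\le cr$. If $u\ge0$ is subharmonic in $B_r(x)$, then $u(x)\le Cr^{-d}\sum_{B_r(x)}u$.
\end{cor}

\begin{proof}
Normalize the sum to be $r^d$. If $u(y)=\lambda$, then $u>\lambda/2$ at no more than $2r^d/\lambda$ vertices. Lemma \ref{lem:lmp}, applied to $u-\lambda/2$, gives a vertex within distance $C(t+r\lambda^{-1/d})$ of $y$ at which $u\ge3\lambda/2$. If $u(x)$ exceeds a large constant, we can repeat this $C\log r$ times without leaving $B_{r/2}(x)$. We then reach a value above $r^d$, which is impossible.
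\end{proof}

The following bound uses level sets of the Green function, as in \cite{LMS}.

\begin{lem}\label{lem:green}
Suppose that a graph is regular at $z$ at scale $t\ge1$, and that $|U|\le h^d$. Then $G=G_U(z,\cdot)$ satisfies
\[
\sum_{x\notin\bb_t(z)}G(x)\le Ch^2,\qquad\sum_xG(x)\le C(h^2+t^{2\kappa}),\qquad G(z)\le C(t+ht^{-1/2}).
\]
\end{lem}

\begin{proof}
Each nonempty set $S_\lambda=\{G>\lambda\}$ is connected and contains $z$. Let $\lambda^*$ be the supremum of the $\lambda\ge0$ with $\|S_\lambda\|\ge t$, or $0$ if there are none. Fix $\lambda<\lambda^*$. The function $G\wedge\lambda-G\wedge(\lambda/2)$ has energy at most $\lambda/2$ and is supported in $S_{\lambda/2}$. The coarea formula and Cauchy--Schwarz give
\[
\bigl(\lambda|S_\lambda|^{1-1/d}\bigr)^2\le C\lambda|S_{\lambda/2}|\le Ch\,\lambda|S_{\lambda/2}|^{1-1/d}.
\]
Taking suprema, $\lambda|S_\lambda|^{1-1/d}\le Ch$ for all $\lambda<\lambda^*$. Since $|S_\lambda|\ge t/2$ for these $\lambda$, we have $\lambda^*\le Cht^{-1/2}$. Moreover
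\[
\sum_xG(x)\wedge\lambda^*\le C\int_0^\infty h^d\wedge(h/\lambda)^{d/(d-1)}\,d\lambda\le Ch^2 .
\]
The set $\{G>\lambda^*\}$ lies in $\bb_t(z)$ and has at most $t^{d/(d-1)}$ vertices. Using $|\nabla G|\le1$ along the path in the definition of regularity, $G(z)\le\lambda^*+Ct$. The three bounds follow, as $2\kappa=1+d/(d-1)$.
\end{proof}

\subsection{Hitting probabilities}

We first extend functions from the cluster to the lattice, cutting out the places where this is costly.

\begin{lem}\label{lem:ext}
Fix $q\ge2d+2$ and $0<a\le1/(q+d+2)$. Let $r$ be large, $m=\lceil r^a\rceil$ and $1\le t\le r$. With probability at least $1-Ce^{-t}$, we have $\sum_{\bb_{20r}}\cR_m^q\le Cr^d$, and the set $\{x\in\bb_{20r}:\cR_m(x)>m\}$ is covered by at most $Ct/m$ balls of radius $Cm$.
\end{lem}

\begin{proof}
For $n\le m$, split the events $E(x,n)$ into $Cn^d$ independent families. By the Chernoff bound, at most $Cr^de^{-cn}+Cn^dr$ of them occur in $\bb_{20r}$, except with probability $Cn^de^{-2r}$. Multiply by $(n+1)^q$ and sum over $n$ to get the first claim. The probability that $E(x,m)$ occurs at $k$ points of $\bb_{20r}$ with mutual distances at least $Cm$ is at most $(Cr^de^{-cm})^k\le e^{-cmk/2}$. Take $k=\lceil Ct/m\rceil$ and consider a maximal separated set to get the second claim.
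\end{proof}

On this event, let $\zeta$ be a cutoff that vanishes on the covering balls, equals $1$ outside their doubles, and has gradient at most $C/m$. Let $N$ be the union of their triples. Then
\begin{equation}\label{eq:N}
|N|\le Ctm^{d-1},\qquad\sum_e|\nabla_e\zeta|\le Ctm^{d-2}.
\end{equation}
Let $\pi(x)$ be the nearest $m$-large vertex to $x$. For $|u|\le1$ put $\hat u=\zeta\cdot(u\circ\pi)$. Let $\cD(x)$ be the sum of $|\nabla_eu|$ over the open edges within distance $C\cR_m(x)$ of $x$. If $\zeta(x)\ne0$, the scale $\cR_m(x)$ is good at $x$. Hence for every lattice edge $e$ at $x\in\bb_{10r}$,
\begin{equation}\label{eq:ext}
|\nabla_e\hat u|\le|\nabla_e\zeta|+\cD(x),\qquad
\cD(x)\le C\cR_m(x)^{d+1}\sum_{e'}\langle x-e'\rangle^{-d-1}|\nabla_{e'}u|,
\end{equation}
where the last sum is over the open edges within distance $Cm$ of $x$.

\begin{prop}\label{prop:hit}
There are $\delta_0,c>0$ such that for $y\in\Z^d$ and $r\ge1$ the following hold with probability at least $1-Ce^{-cr}$.
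\begin{enumerate}
\item[(a)] $|B_{r/100}(y)|\ge2\delta_0r^d$.
\item[(b)] If $y\in\Gamma$, $A\subset B_r(y)$ and $|A|\ge\delta_0r^d$, then the walk from $y$ hits $A$ before leaving $B_{4r}(y)$ with probability at least $c$.
\end{enumerate}
\end{prop}

When (a) and (b) hold we call the pair $(y,r)$ \emph{nice}.

\begin{proof}
Take $y=0$. We may assume that $r$ is large and that $\cR$ is at most a small multiple of $r$ on $\bb_r$. Then (a) follows from Lemma \ref{lem:lmp}, applied to $u=\one_\Gamma$ at $[0]$.

Let $u(x)$ be the probability in (b) for the walk from $x$, and let $\beta>0$ be small. The function $v=u+\beta$ is positive and superharmonic in $B_{4r}$. Apply \eqref{eq:cacc} to $w=v$ and the cutoff $\eta/v$, where $\eta=1$ on $\bb_{3r}$ and $\eta=0$ off $\bb_{4r}$. Since $(a-b)^2/ab\ge\log^2(a/b)$, the energy of $\log v$ in $B_{3r}$ is at most $Cr^{d-2}$. Put
\[
w=\log\frac{1+\beta}{v}\Big/\log\frac{1+\beta}{\beta}
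\]
on $\Gamma$, and $w=0$ elsewhere. Then $0\le w\le1$, $w=0$ on $A$, and $w\ge1/2$ at the vertices of $\Gamma$ where $u\le\beta$.

Use Lemma \ref{lem:ext} with $t=\beta r$. By \eqref{eq:N}, \eqref{eq:ext} and Cauchy--Schwarz,
\[
\sum_{e\subset\bb_{2r}}|\nabla_e\hat w|\le Cr^{d-1}\Bigl(\beta+\frac1{\log(1/\beta)}\Bigr).
\]
Also $\hat w=w$ on $\Gamma\setminus N$, and $|N|=o(r^d)$. By the $L^1$ Poincar\'e inequality on $\Z^d$, we can therefore fix $\beta$ so that $u\le\beta$ at no more than $\epsilon_0r^d$ vertices of $B_r$. Lemma \ref{lem:lmp}, applied to $\beta-u$, gives $u(0)\ge\beta/2$.
\end{proof}

Suppose $H$ is harmonic and the relevant pairs are nice. Applying (b) to the sets where $H$ is above or below its median on $B_s(x)$ gives $\osc_{B_s(x)}H\le(1-c)\osc_{B_{10s}(x)}H$. So there is a $\gamma\in(0,1/2]$ such that
\begin{equation}\label{eq:holder}
\osc_{B_s(x)}H\le C(s/r)^{2\gamma}\osc_{B_r(x)}H
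\end{equation}
whenever $H$ is harmonic in $B_r(x)$ and all pairs with center in $\bb_r(x)$ and radius in $[s,r]$ are nice.

\begin{cor}\label{cor:lower}
Suppose that $(y,2h)$ is nice for all $y\in\bb_h(z)$, and that $U\supset B_{10h}(z)$ is finite. Suppose that the walk from $b$ hits every set containing half of $B_h(z)$ before leaving $U$ with probability at least $c_1$. Then $G_U(b,\cdot)\ge cc_1h^{2-d}$ on $B_h(z)$. The hypothesis on $b$ holds for $b=z\in\Gamma$. The conclusion also holds in $\omega^F$, if $F$ and its shell avoid $\bb_{11h}(z)$.
\end{cor}

\begin{proof}
A set $A\subset B_h(z)$ has capacity at most $Ch^{d-2}$ relative to $U$. By the last exit decomposition, the walk from $b$ hits it with probability at most $Ch^{d-2}\max_AG_U(b,\cdot)$. So $G_U(b,\cdot)\ge cc_1h^{2-d}$ on at least half of $B_h(z)$. This function is superharmonic, and Proposition \ref{prop:hit}(b) spreads the bound to the whole ball.
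\end{proof}

By the Borel--Cantelli lemma, almost surely for all large $R$,
\begin{equation}\label{eq:standing}
\cR(x)\le C\ell\quad\text{and}\quad(x,r)\text{ is nice,}\qquad\text{for all }x\in\bb_{4R}\text{ and }r\ge C\ell .
\end{equation}
Call $x$ \emph{exceptional} (for $R$) if $\cR(x)>\ell^{1/(2d)}$.

\begin{lem}\label{lem:sparse}
Almost surely, for all large $R$ and all $z\in\bb_{4R}$, the exceptional vertices of $\bb_{\ell^2}(z)$ are covered by balls of radius at least one whose radii sum to at most $C\ell$.
\end{lem}

\begin{proof}
At each exceptional $x$ some $E(x,n)$ occurs with $n\ge\ell^{1/(2d)}-1$. By the Vitali covering lemma it suffices to bound $\sum n_i$ over families of such events whose balls $\bb_{Cn_i}(x_i)$ are disjoint. The events in such a family are independent. So a family with $\sum n_i\ge k$ occurs with probability at most
\[
e^{-ck/2}\prod_{x,n}(1+Ce^{-cn/2})\le2e^{-ck/2}.
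\]
Take $k=C\ell$ and apply Borel--Cantelli.
\end{proof}

\section{Mean value property}\label{sec:mean}

Fix a smooth $f$ supported in $\bb_r$, with $|\nabla^kf|\le r^{-k}$ for $0\le k\le d+7$. A harmonic function on $\mathbb R^d$ integrates to zero against $\Delta f$. We measure the failure of this on the cluster by
\[
\cY(f)=r^{3-d}\sup_H\Bigl|\sum_{x\in\Z^d}H(x)\Delta f(x)\Bigr| .
\]
The supremum is over all $H:\Z^d\to[-1,1]$ that are harmonic for $\omega$ in $\bb_{10r}$ and vanish at the vertices that are not $r$-large. This class contains the bounded harmonic functions on $B_{10r}$, suitably normalized and extended by zero off $\Gamma$. For large $r$, $\cY(f)$ depends only on the edges in $\bb_{20r}$. We use the same notation for translates of $f$.

\begin{prop}\label{prop:tail}
Uniformly in $r\ge1$ and $f$, we have $\PP(\cY(f)>t)\le Ce^{-ct}$.
\end{prop}

\subsection{Estimates in a typical environment}

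Put $\lambda=r^{-2}$, and let $v$ be the bounded solution of
\[
(\lambda-\cL)v=\lambda f-\sigma\Delta f\quad\text{on }\Gamma .
\]
Let $\xi=v-f$ on $\Gamma$ and $\xi=0$ elsewhere. Note that $|v|\le C$. In this subsection $\|\cdot\|_q$ is the $L^q$ norm over the environment, and $\delta>0$ is small in terms of $\gamma$ and $d$.

\begin{lem}\label{lem:annealed}
For all $x$, $\|\xi(x)\|_2\le Cr^{-1+2\delta}$ and $|\EE\xi(x)|\le Cr^{-1}$.
\end{lem}

\begin{proof}
In this proof the environment is conditioned on $0\in\Gamma$. Let $Z$ be a centered Gaussian vector with covariance $2\sigma I$. If $|\Psi|+|\nabla\Psi|\le C\langle x\rangle^4$, then for $t\ge1$,
\begin{equation}\label{eq:clt}
\|E_0\Psi(X_t/\sqrt t)-E\Psi(Z)\|_2\le Ct^{-1/2+\delta}.
\end{equation}
To see this, use \eqref{eq:lclt} for $|x|\le t$ and \eqref{eq:cv} for $|x|>t$, replace $\theta^{-1}\one_\Gamma$ by $1$ using \eqref{eq:dens}, and compare the resulting Riemann sum with the integral. Taking $\Psi(x)=(e^{i\sqrt t\,k\cdot x}-1)/(|k|\sqrt t)$, we get
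\begin{equation}\label{eq:char}
\|E_0e^{ik\cdot X_t}-e^{-\sigma t|k|^2}\|_2\le C|k|(1+t)^\delta ,
\end{equation}
and this is trivially true for $t\le1$ as well.

We do better for the mean $\Phi_t(k)=\EE E_0e^{ik\cdot X_t}$, which is real by symmetry. Reversibility and translation invariance give
\begin{equation}\label{eq:double}
\Phi_{2t}(k)=\EE\bigl|E_0e^{ik\cdot X_t}\bigr|^2 .
\end{equation}
By \eqref{eq:char}, the error $\epsilon_t=|\Phi_t(k)-e^{-\sigma t|k|^2}|$ therefore satisfies
\begin{equation}\label{eq:rec}
\epsilon_{2t}\le2\epsilon_t+C|k|^2(1+t)^{2\delta}.
\end{equation}

By symmetry the annealed covariance of $X_t$ is a scalar $V(t)$ times the identity. Expanding \eqref{eq:double} at $k=0$ and using \eqref{eq:clt} with $\Psi(x)=x_1$, we get $V(2t)=2V(t)+O(t^{2\delta})$ for $t\ge1$. Since $V(t)/t\to2\sigma$, it follows that $V(t)=2\sigma t+O(t^{2\delta})$. Applying \eqref{eq:clt} to the remainder after the quadratic term of the cosine now gives
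\[
\epsilon_s\le C|k|^2(1+s)^{2\delta}+C|k|^4(1+s)^{3/2+\delta}.
\]
Use this for $s\le r^{3/2}$, and iterate \eqref{eq:rec} to reach larger times. For $\delta\le1/8$ the result is
\begin{equation}\label{eq:meanchar}
\epsilon_t\le C(1+tr^{-3/2})\,r^{-3/2}\langle rk\rangle^4 .
\end{equation}

Finally, write $f(x)=\int\hat f(k)e^{ik\cdot x}dk$, where $|\hat f(k)|\le Cr^d\langle rk\rangle^{-d-7}$. For $x\in\Gamma$,
\[
\xi(x)=\int\hat f(k)e^{ik\cdot x}(1+\sigma r^2|k|^2)\int_0^\infty\lambda e^{-\lambda t}\bigl(E_xe^{ik\cdot(X_t-x)}-e^{-\sigma t|k|^2}\bigr)\,dt\,dk .
\]
The two claims follow from \eqref{eq:char} and \eqref{eq:meanchar}.
\end{proof}

Let $s_0$ be a power of two comparable to $r^{1/(4d)}$. For a dyadic cube $Q$ put $\xi_Q=|Q|^{-1}\sum_Q\xi$. We estimate its variance by resampling edges, following the method of \cite{GO,Da}.

\begin{lem}\label{lem:var}
If $Q$ meets $\bb_{5r}$ and has side $s\in[s_0,r]$, then $\EE\xi_Q^2\le Cr^{-2}\log(2r/s)$. Moreover,
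\[
\EE\Bigl[r^{-d}s_0^d\sum_Q\xi_Q^2\Bigr]\le Cr^{-2},
\]
where the sum is over the cubes of side $s_0$ meeting $\bb_{4.8r}\setminus\bb_{2.2r}$.
\end{lem}

\begin{proof}
Set $\nabla_ev=0$ when $e$ is not an edge of $\Gamma$. By Lemma \ref{lem:Z}(a), for every fixed $q$,
\begin{equation}\label{eq:gradv}
\|\nabla_ev\|_q\le Cr^{d-2}(r+|e|)^{1-d}.
\end{equation}
Use superscripts $+$ and $-$ for the configurations with $e=\{a,b\}$ open and closed. If $a,b\in\Gamma^-$, then
\[
v^+(x)-v^-(x)=(v^+(b)-v^+(a))\bigl(g^-_\lambda(x,a)-g^-_\lambda(x,b)\bigr).
\]
Suppose instead that $a\in\Gamma^-$ and that $b$ lies in a finite cluster $K_e$ of $\omega^-$. Then for $x\in\Gamma^-$,
\[
v^+(x)-v^-(x)=(v^+(b)-v^+(a))\,g^-_\lambda(x,a).
\]
Summing the equation for $v^+$ over $K_e$ gives $|v^+(b)-v^+(a)|\le C|K_e|r^{-2}$. In this case $\xi_Q$ also gains the term $|Q|^{-1}\sum_{K_e\cap Q}\xi^+$. If neither endpoint is in $\Gamma^-$, nothing changes.

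We insert these three contributions into the Efron--Stein inequality. Recall that $\diam K_e$ has an exponential tail. The first contribution is bounded using Lemma \ref{lem:Z}(a). By Jensen's inequality, translation invariance and Lemma \ref{lem:Z}(c), the second totals at most $Cr^{-4}/\lambda=Cr^{-2}$. For the third, interpolate between Lemma \ref{lem:annealed} and $|\xi|\le C$, and use H\"older's inequality. It totals at most $C|Q|^{-1}r^{-2+8\delta}\le Cr^{-2}$. Together with the bound on the mean, this gives, with $x_Q$ the center of $Q$,
\begin{equation}\label{eq:ES}
\EE\xi_Q^2\le Cr^{-2}+C\sum_e\|\nabla_ev\|_4^2\,(s+|e-x_Q|)^{2-2d}.
\end{equation}
The first claim follows from \eqref{eq:gradv}.

Off $\bb_r$ we have $v=\xi$ and $\cL v=\lambda v$. So Lemma \ref{lem:annealed} and the Caccioppoli inequality give
\begin{equation}\label{eq:ann}
r^{-d}\sum_{2r\le|e|\le5r}\|\nabla_ev\|_2^2\le Cr^{-4+4\delta}.
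\end{equation}
Since $\|\cdot\|_4\le\|\cdot\|_2^{1/3}\|\cdot\|_8^{2/3}$, the same average of $\|\nabla_ev\|_4^2$ is at most $Cr^{-5/2}$. Now average \eqref{eq:ES} over the cubes in the second claim. The edges in \eqref{eq:ann} contribute at most $Cr^{-5/2}\log r$, and the others at most $Cr^{-2}$.
\end{proof}

\begin{lem}\label{lem:typical}
For large $r$, with probability at least $7/8$, every $H$ that is harmonic and bounded by $1$ in $B_{6r}$ satisfies $|(\Delta f,H)|\le Cr^{d-3}$.
\end{lem}

\begin{proof}
With probability tending to one, $\cR\le s_0$ on $\bb_{7r}$, and all pairs with center there and radius at least $cs_0$ are nice. Assume this. Let $\eta$ be a cutoff equal to $1$ on $\bb_{3r}$ and to $0$ off $\bb_{4r}$. Then
\[
-\sigma(\Delta f,H)=\lambda(\xi,\eta H)+\cE(v,\eta H)-\cE(\eta v,H),
\]
since the last term is zero.

In the difference of the last two terms only edges with $\nabla\eta\ne0$ contribute. By the Caccioppoli inequality for $v$ and for $H$, it is at most $Cr^{d-2}(r^{-d}\sum v^2)^{1/2}$ in absolute value, with the sum over $B_{4.5r}\setminus B_{2.5r}$. A cube $Q$ of side $s_0$ contains at least $c|Q|$ vertices of $\Gamma$, any two of which are joined by a path of length $Cs_0$. Hence
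\[
r^{-d}\sum v^2\le Cr^{-d}s_0^d\sum_Q\xi_Q^2+Cs_0^{d+1}r^{-d}\sum_{2r\le|e|\le5r}|\nabla_ev|^2 .
\]
By Lemma \ref{lem:var} and \eqref{eq:ann}, the right side has expectation at most $Cr^{-2}$.

For the first term, \eqref{eq:holder} shows that $\eta H$ oscillates by at most $C(s/r)^{2\gamma}$ on the part of $\Gamma$ in a cube of side $s\ge s_0$. Approximate $\eta H$ by a constant on each dyadic cube, and telescope over $s$. This gives
\[
|(\xi,\eta H)|\le C\sum_{s_0\le s\le r}(s/r)^{2\gamma}\sum_{Q\text{ of side }s}|Q||\xi_Q|+C(s_0/r)^{2\gamma}\sum_{\bb_{5r}}|\xi| ,
\]
where $s$ is dyadic and $Q$ meets $\bb_{5r}$. The right side has expectation at most $Cr^{d-1}$, by Lemmas \ref{lem:annealed} and \ref{lem:var}. Neither bound depends on $H$, so Markov's inequality completes the proof.
\end{proof}

\subsection{Exponential tails}

We use the sequential coupling of Marton \cite{Ma}. It allows us to approximate a harmonic function in an unlikely environment by a harmonic function in a typical one.

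\begin{proof}[Proof of Proposition \ref{prop:tail}]
Since $\cY\le Cr$, we may assume that $r$ is large and $1\le t\le r$. Let $q$ be a large constant, specified below, and put $a=1/(q+d+2)$. Apply Lemma \ref{lem:ext} with $m=\lceil r^a\rceil$ if $t\le r^{a/2}$, and with $m=\lceil r^{a/(4d)}\rceil$ otherwise. In the first case $N$ is empty, and in the second $m^{d-1}\le t^{1/2}$. So $|N|\le Ct^{3/2}$ in both cases.

Let $A$ be the intersection of the event of that lemma with $\{\cY>Kt\}$. We assume that $\PP(A)\ge e^{-t}$ and obtain a contradiction for large $K$. For $\omega\in A$, let $H$ attain the supremum defining $\cY$.

\emph{The coupling.} Enumerate the edges and take independent uniform variables $u_e\in[0,1]$. Put $\omega'_e=\one_{u_e<p}$ and $\omega_e=\one_{u_e<p_e}$. Here $p_e$ is the probability under $\PP(\cdot\mid A)$ that $e$ is open, given the earlier coordinates of $\omega$. Then $\omega'$ has law $\PP$ and $\omega$ has law $\PP(\cdot\mid A)$. Primed objects will refer to $\omega'$. By the chain rule for relative entropy and Pinsker's inequality, $\EE\sum_e(p_e-p)^2\le t$. Given $\omega$, the variables $\omega'_e$ are independent, and $\omega'_e\ne\omega_e$ with probability at most $C|p_e-p|$.

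Write $\|\alpha\|_s=(r^{-d}\EE\sum_x|\alpha(x)|^s)^{1/s}$ for a random field $\alpha$, and put
\[
\Theta(x)=\one_N(x)+\sum_e\one_{\omega_e\ne\omega'_e}\langle x-e\rangle^{-d-1}.
\]
If $\alpha\ge0$ depends only on $\omega$, $\beta\ge0$ depends only on $\omega'$, and $1/s+1/s^*=1/2$, then
\begin{equation}\label{eq:marton}
\EE\sum_x\Theta(x)\alpha(x)\beta(x)\le Ct^{3/4}r^{d/2}\|\alpha\|_s\|\beta\|_{s^*}.
\end{equation}
For the term $\one_N$ this is H\"older's inequality. For the term of an edge $e$, bound $\beta(x)$ by the sum of its values at $\omega'_e=0$ and $\omega'_e=1$. This sum does not depend on $\omega'_e$, and its moments are comparable to those of $\beta(x)$. We may then replace the indicator by $C|p_e-p|$. Now apply H\"older's inequality for each fixed value of $e-x$, and sum over these values.

Consider the field $r|\nabla H|$ on the open edges in $\bb_{9r}$. Its $\|\cdot\|_2$ norm is bounded, by the Caccioppoli inequality. Its $\|\cdot\|_4$ norm is at most $Ct^C$ by Lemma \ref{lem:Z}(d), because the law of $\omega$ has density at most $e^t$. The exponent here does not depend on $q$. By interpolation, its $\|\cdot\|_{s'}$ norm is at most $Ct^{1/4}$ for some constant $s'>2$. Fix $s\in(2,s')$. Form $\hat H$ and $\cD$ from $H$ as in \eqref{eq:ext}. If $q$ is large, H\"older's inequality gives
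\begin{equation}\label{eq:alpha}
\|\one_{\bb_{8r}}\cR_m^{d+1}\cD\|_s\le Ct^{1/4}/r,\qquad\|\one_{\bb_{8r}}\cR_m^{d+1}\|_s\le C .
\end{equation}

\emph{The approximation.} With probability at least $3/4$, the conclusion of Lemma \ref{lem:typical} holds for $\omega'$ and $\cZ'\le m$ on $\bb_{20r}$. We work on this event. For lattice edges $e\subset\bb_{8r}$, put
\[
J(e)=\one_{e\text{ is an edge of }\Gamma'}\nabla_e\hat H-\omega_e\nabla_eH .
\]
Let $x$ be an endpoint of $e$ and let $n=\cR_m(x)\vee\cR'(x)$. Suppose that $x\notin N$ and that $\omega=\omega'$ on $\bb_{3n+2}(x)$. Then $n\le m$. So $x$ is $m$-large in $\omega$ if and only if it is $n$-large, which happens if and only if $x\in\Gamma'$. It follows that $J(e)=0$ and $H(x)=\hat H(x)\one_{\Gamma'}(x)$. If the supposition fails, then $\Theta(x)\cR_m(x)^{d+1}\cZ'(x)^{d+1}\ge c$. By \eqref{eq:ext}, in all cases,
\begin{align}
|J(e)|&\le\one_{e\text{ is an edge of }\Gamma'}|\nabla_e\zeta|+C\,\Theta\,\cR_m^{d+1}\cD\,\cZ'^{\,d+1}(x),\label{eq:J}\\
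|H-\hat H\one_{\Gamma'}|(x)&\le C\,\Theta\,\cR_m^{d+1}\cZ'^{\,d+1}(x).\label{eq:Hhat}
\end{align}

For $y\in\Gamma'$, let $w(y)$ be a subsequential limit, as $\lambda\to0$, of
\[
\sum_eJ(e)\,\nabla_e\,g'_\lambda([\,\cdot\,]',y).
\]
These sums are bounded in $\lambda$ by Lemma \ref{lem:Z}(a). For $y\in B'_{7r}$, let $\psi$ be the indicator of $\{x:[x]'=y\}$, which is supported well inside $\bb_{8r}$. Then
\[
-\cL'w(y)=\sum_eJ(e)\nabla_e\psi=\cE'(\hat H,\one_y)-\cE(H,\psi)=-\cL'\hat H(y).
\]
So $H'=\hat H-w$ is harmonic in $B'_{7r}$.

In \eqref{eq:J}, use Lemma \ref{lem:Z}(b) on each of the $Ct/m$ balls for the first term, and Lemma \ref{lem:Z}(a) for the second. This gives
\[
\sum_{B'_{7r}}|w|\le Ctm^{d-2}r+Cr\sum_{\bb_{8r}}\Theta\,\cR_m^{d+1}\cD\,\cZ'^{\,d+2}.
\]
By \eqref{eq:marton} and \eqref{eq:alpha}, the last term has expectation at most $Ctr^{d/2}\le Ctr^{d-1}$. The same bound holds for the sum of the right side of \eqref{eq:Hhat}. By Markov's inequality, with positive probability,
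\[
\sum_{B'_{7r}}|w|+\sum_{\bb_{7r}}|H-H'\one_{\Gamma'}|\le Ctr^{d-1}.
\]
Since $t\le r$, Corollary \ref{cor:mvi} shows that $|H'|\le C$ on $B'_{6r}$. Lemma \ref{lem:typical} for $H'$ now gives
\[
\Bigl|\sum_xH\Delta f\Bigr|\le Cr^{d-3}+Cr^{-2}\cdot tr^{d-1}.
\]
That is, $\cY\le Ct$, which contradicts $\omega\in A$ when $K$ is large.
\end{proof}

\subsection{Averages over balls}

Fix a smooth radial probability density $\varphi$ supported in $\bb_{1/2}$. Put $\varphi_s=s^{-d}\varphi(\cdot/s)$ and
\[
M_sH(x)=\theta^{-1}\sum_{y\in\Gamma}\varphi_s(y-x)H(y).
\]
By Newton's theorem, $\varphi_1-\varphi_2$ is the Laplacian of a smooth function supported in the unit ball. Apply Proposition \ref{prop:tail} to its rescalings and use Borel--Cantelli. Almost surely, for all large $R$, all $x\in\bb_{4R}$, all dyadic $s$ and all $H$ harmonic in $B_{10s}(x)$,
\begin{equation}\label{eq:step}
|M_sH(x)-M_{2s}H(x)|\le C\,\frac{\ell+\log s}{s}\max_{B_{11s}(x)}|H| .
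\end{equation}
By \eqref{eq:dens}, $M_s1(x)\to1$ almost surely along dyadic $s$. Summing \eqref{eq:step} therefore gives
\begin{equation}\label{eq:M1}
|M_s1(x)-1|\le C\ell/s\qquad(\ell\le s\le R).
\end{equation}
This extends to nonlattice $x$, since $M_s1$ is $C/s$-Lipschitz.

\begin{lem}\label{lem:visc}
Almost surely the following holds for all large $R$, all $x\in B_{3R}$ and all dyadic $r\in[C\ell,R/20]$. If $H$ is harmonic in $B_{20r}(x)$, $0\le H\le\phi$ there, and $\phi+r|\nabla\phi|\le C\phi(x)$ on $\bb_{20r}(x)$, then
\[
H(x)\le\varphi_r*\phi(x)+C(\ell/r)^\gamma\phi(x).
\]
\end{lem}

\begin{proof}
Normalize $\phi(x)=1$ and take a dyadic $s\asymp\sqrt{\ell r}$. By \eqref{eq:holder} and \eqref{eq:M1}, $H(x)=M_sH(x)+O((\ell/r)^\gamma)$. By \eqref{eq:step}, $M_sH(x)=M_rH(x)+O(\ell/s)$. Next, $M_rH(x)\le M_r\phi(x)$. Replacing $\psi=\varphi_r(\cdot-x)\phi$ by $\psi*\varphi_s$ in the sum defining $M_r\phi(x)$, we get
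\[
M_r\phi(x)=\int\psi\,M_s1+O(s/r)=\varphi_r*\phi(x)+O(s/r+\ell/s).\qedhere
\]
\end{proof}

At the origin we need, and have, a smaller error.

\begin{lem}\label{lem:origin}
Almost surely on $\{0\in\Gamma\}$, for all large dyadic $r$, every $H$ that is harmonic and bounded by $1$ in $B_{50r}$ satisfies $|H(0)-M_rH(0)|\le C(\log r)/r$.
\end{lem}

\begin{proof}
Take $\psi=a+\nu\cdot x+\chi_\nu$ from \eqref{eq:AD} with $k=1$. By \eqref{eq:corr}, Markov's inequality and Borel--Cantelli, $\|\chi_\nu\|_{B_r}\le|\nu|\log r$ for all $\nu$ and all large dyadic $r$. In the same way \eqref{eq:dens} gives $|M_r\,\mathrm{id}(0)|\le\log r$, where $\mathrm{id}(x)=x$. Since $\|\psi\|_{B_r}\le C$ and $\Gamma$ has density $\theta$, we have $|a|\le C$ and $|\nu|\le C/r$. With \eqref{eq:M1}, it follows that $|\psi(0)-M_r\psi(0)|\le C(\log r)/r$.

Let $H_1=H-\psi$. By Corollary \ref{cor:mvi}, $\max_{B_s}|H_1|\le C(s/r)^2$ for $s_1\le s\le11r/2$, where $s_1=s_1(\omega)$ is dyadic and does not depend on $r$. Summing \eqref{eq:step} over $s_1\le s<r$ gives
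\[
|H_1(0)-M_rH_1(0)|\le C(\omega)r^{-2}+C(\log r)/r .\qedhere
\]
\end{proof}

For $o\in\Z^d$ and $|x|<|o|$, define the Poisson kernel
\[
P^o(x)=\frac{|o|^2-|x|^2}{2|o|\,|x-o|^d}.
\]
It is harmonic in the continuum sense, so its integral over any sphere centered at $0$ and of radius less than $|o|$ is at most $C$.

\begin{prop}\label{prop:mean}
Almost surely on $\{0\in\Gamma\}$ the following holds for all large $R$, all integers $\rho\in[R/4,2R]$ and all $o\in\Z^d$ with $\rho+\ell\le|o|\le4R$. If $H$ is harmonic in $B_\rho$ and $|H|\le P^o$ there, then
\[
\Bigl|\sum_{B_\rho}H-\theta|\bb_\rho|H(0)\Bigr|\le C\ell .
\]
\end{prop}

\begin{proof}
Let $\eta$ be a smooth radial cutoff equal to $1$ on $\bb_{\rho-2\ell}$ and to $0$ off $\bb_{\rho-\ell}$, with $|\nabla^k\eta|\le C_k\ell^{-k}$. Take a dyadic $r\in[\rho/200,\rho/100]$. Replacing $\sum_{B_\rho}H$ by $(\eta,H)$ costs at most $C\ell$. Since $|H|\le CR^{1-d}$ on $B_{\rho/2}$, Lemma \ref{lem:origin} shows that replacing $|\bb_\rho|H(0)$ by $(\int\eta)M_rH(0)$ also costs at most $C\ell$. It remains to bound $(\Delta V,H)$, where $V$ is the radial solution of
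\[
\Delta V=\eta-\Bigl(\int\eta\Bigr)\varphi_r
\]
that vanishes off $\bb_{\rho-\ell}$. Integrating the radial equation gives $|\nabla^kV(x)|\le C_k(\rho-|x|)^{2-k}$.

Take a Whitney cover of $\bb_{\rho-\ell}$ by balls $\bb_{r_j}(x_j)$ with $r_j=(\rho-|x_j|)/100$. The balls $\bb_{20r_j}(x_j)$ split into a bounded number of disjoint families. A smooth partition of unity writes $V=C\sum_jr_j^2f_j$, where each $f_j$ is a test function for $\bb_{r_j}(x_j)$ of the kind fixed at the start of this section. Hence
\[
|(\Delta V,H)|\le C\sum_ja_j\cY(f_j),\qquad a_j=r_j^{d-1}P^o(x_j).
\]
The weights of the balls with $r_j$ in a given dyadic range sum to at most $C$. So $a_j\le C$ and $\sum a_j\le C\ell$. Within one disjoint family the $\cY(f_j)$ are independent, and Proposition \ref{prop:tail} gives
\[
\EE\exp\Bigl(c\sum_ja_j\cY(f_j)\Bigr)\le e^{C\ell}.
\]
Thus $\sum_ja_j\cY(f_j)\le C\ell$ except with probability $R^{-5d}$. Sum over $\rho$ and $o$ and apply Borel--Cantelli.
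\end{proof}

Taking $H$ constant and $|o|\approx3R$ gives
\begin{equation}\label{eq:vol}
\bigl||B_\rho|-\theta|\bb_\rho|\bigr|\le C\ell R^{d-1}.
\end{equation}

\subsection{Pointwise bounds on harmonic measure}

For $z\in\Z^d$ and an integer $h$, put
\[
\rho=\lfloor|z|\rfloor,\qquad D(z,h)=B_\rho\setminus B_h(z).
\]
Let $H_{z,h}(x)$ be the probability that the walk from $x$ leaves $D(z,h)$ at a vertex of $B_h(z)$. Let $o$ be a lattice point nearest to $(\rho+h)z/|z|$.

\begin{prop}\label{prop:harm}
There is a $K$ such that almost surely on $\{0\in\Gamma\}$, for all large $R$, the following holds whenever $R/3\le|z|\le2R$ and $K\ell\le h\le\ell^2$. The function $H=H_{z,h}$ satisfies
\begin{gather}
H\le Ch^{d-1}P^o\text{ on }B_\rho,\qquad c\le(R/h)^{d-1}H(0)\le C,\label{eq:Hbounds}\\
\Bigl|\sum_{B_{\rho'}}H-\theta|\bb_{\rho'}|H(0)\Bigr|\le C\ell h^{d-1}\quad\text{for integers }\rho'\in[R/4,\rho-h].\label{eq:Hmean}
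\end{gather}
\end{prop}

\begin{proof}
Write $s(x)=(|o|^2-|x|^2)/(2|o|)$ and $q(x)=|x-o|$. Then $P^o=sq^{-d}$, and $h/4\le s\le q$ on $\bb_\rho$. A direct computation gives
\[
\Delta(s^\alpha q^{-a})=s^{\alpha-2}q^{-a}\Bigl(\alpha(\alpha-1)\frac{|x|^2}{|o|^2}+\alpha(a-d)\frac s{|o|}+a(a+2-d-2\alpha)\frac{s^2}{q^2}\Bigr).
\]
So $\Psi=\epsilon s^{1-\gamma}q^{-d}-sq^{-d-\gamma}$ satisfies
\[
-\Delta\Psi\ge s^{-1-\gamma}q^{-d}\Bigl(\epsilon\gamma(1-\gamma)\frac{|x|^2}{|o|^2}-2d\gamma\epsilon\frac{s^2}{q^2}+d\gamma\Bigl(\frac sq\Bigr)^{2+\gamma}\Bigr).
\]
If $s/q$ is small, then $|x|\ge|o|/2$ and the first term dominates the second. Otherwise the third does, once $\epsilon$ is small. Hence $\phi=P^o+h^\gamma\Psi/4$ satisfies, on $\bb_\rho$,
\[
\tfrac12P^o\le\phi\le\tfrac32P^o,\qquad|\nabla\phi|\le C\phi/s,\qquad-\Delta\phi\ge c(h/s)^\gamma\phi/s^2 .
\]

Let $\mu=\max_{B_\rho}H/\phi$, attained at $x$. We claim that $q(x)\le10h$, which gives $\mu\le Ch^{d-1}$. Suppose not, and let $\epsilon_1$ be a small constant.

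If $\rho-|x|\le\epsilon_1h$, then by \eqref{eq:standing} the walk from $x$ leaves $B_\rho$ within distance $C\epsilon_1h$ with probability at least $c$. So $H(x)\le(1-c)(1+C\epsilon_1)\mu\phi(x)$, a contradiction for small $\epsilon_1$. Otherwise $H$ is harmonic in $B_{20r}(x)$ for a dyadic $r$ comparable to $s(x)$, and Lemma \ref{lem:visc} gives
\[
H(x)\le\mu\phi(x)\bigl(1-c(h/s)^\gamma+C(\ell/s)^\gamma\bigr).
\]
This is a contradiction for large $K$.

We have proved the upper bounds in \eqref{eq:Hbounds}, and Proposition \ref{prop:mean} then gives \eqref{eq:Hmean}. By Proposition \ref{prop:hit}, $H\ge c$ on at least $ch^d$ vertices of $B_{\rho-h}\setminus B_{\rho-2h}$, namely those near $B_h(z)$. Subtracting \eqref{eq:Hmean} at the radii $\rho-h$ and $\rho-2h$, we find
\[
ChR^{d-1}H(0)\ge ch^d-C\ell h^{d-1}.
\]
This is the lower bound on $H(0)$, for large $K$.
\end{proof}

We will use two consequences of \eqref{eq:Hbounds}:
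\begin{equation}\label{eq:sums}
\sum_{B_\rho}H^2\le C\ell h^d,\qquad\sum_{B_{\rho_2}\setminus B_{\rho_1}}H\le C(\rho_2-\rho_1)h^{d-1}\quad\text{for integers }\rho_1<\rho_2\le\rho .
\end{equation}

\section{Upper bounds}\label{sec:upper}

Give each vertex an independent stack of independent, uniformly chosen neighbors. A particle leaving a vertex follows the next unused entry of its stack. In \emph{IDLA in a finite set $D$}, particles settle at unoccupied vertices of $D$, and are frozen when they step out of $D$. By the abelian property \cite{DF}, the outcome does not depend on the order in which particles move. Thus frozen particles may be released later, using the remaining entries, which are again independent. The occupied set increases with $D$ and with the number of particles. We write $\mathbf P$ for the law of the stacks.

Start particles at $x_1,\dots,x_n$, possibly with some vertices already occupied. Fix a set $T$ disjoint from $D$. Let $H(x)$ be the probability that the walk from $x$ leaves $D$ at a vertex of $T$, and put $\mu=\sum_iH(x_i)$. Let $W$ be the number of particles frozen in $T$, and let $A$ be the set of newly occupied vertices. Optional stopping, applied to one particle at a time, gives
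\[
\mathbf E\Bigl[(1+\lambda)^W\prod_{x\in A}(1+\lambda H(x))\Bigr]=\prod_i(1+\lambda H(x_i)).
\]
Applying this with $-\lambda$ and with $\lambda$, where $0<\lambda\le1/2$, we obtain for every fixed $A_0\subset D$,
\begin{align}
\mathbf E(1-\lambda)^W&\le\exp\Bigl(-\lambda\Bigl(\mu-\sum_DH\Bigr)+\lambda^2\sum_DH^2\Bigr),\label{eq:low}\\
\mathbf E\bigl[(1+\lambda)^W;A\supset A_0\bigr]&\le\exp\Bigl(\lambda\Bigl(\mu-\sum_{A_0}H\Bigr)+\lambda^2\sum_DH^2\Bigr).\label{eq:up}
\end{align}
These are versions of the bounds in \cite[Section 2]{AG2}, which refine the argument of \cite{LBG}. Take in particular $D=U\setminus\{y\}$, $T=\{y\}$ and $\lambda=1/2$, so that $H=G_U(\cdot,y)/G_U(y,y)$. Then \eqref{eq:low} gives
\begin{equation}\label{eq:fill}
\sum_iG_U(x_i,y)\ge3\sum_{x\in U}G_U(x,y)\quad\Longrightarrow\quad\mathbf P(\text{no particle reaches }y)\le e^{-\mu/4}.
\end{equation}

For the rest of this section, fix an environment with $0\in\Gamma$ for which the almost sure statements above hold. Let $\mathcal J(R)\subset\cI(|B_R|)$ be the set occupied when $|B_R|$ particles from $0$ perform IDLA in $B_R$. Let $W(z,h)$ be the number frozen in $B_h(z)$ when these particles instead perform IDLA in $D(z,h)$.

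\subsection{The inner error}

\begin{prop}\label{prop:inner}
Almost surely, for all large $R$, $\mathcal J(R)$ contains
\[
A_R=B_{R-C\ell^\kappa}\cup\{z\in B_{R-C\ell}:z\text{ is not exceptional}\}.
\]
\end{prop}

\begin{proof}
Let $K\ell\le h\le\ell^2$. Take $z\in\Gamma$ with $\cR(z)^\kappa\le h$ and $R/2\le|z|\le R-C_1h$, where $C_1$ is large. First run IDLA in $D(z,h)$. By Proposition \ref{prop:harm}, \eqref{eq:vol} and \eqref{eq:sums},
\[
\mu-\sum_DH\ge\bigl(|B_R|-\theta|\bb_{\rho-h}|\bigr)H(0)-Ch^d\ge(cC_1-C)h^d .
\]
Given $C_2$, we can choose $C_1$ so that \eqref{eq:low} with $\lambda=1/\ell$ gives
\[
\mathbf P(W(z,h)<C_2h^d)\le e^{-h^d/\ell}.
\]

Now release the particles frozen in $B_h(z)$, and run them in $U=B_{10h}(z)$. By Lemmas \ref{lem:iso} and \ref{lem:green}, $\sum_xG_U(x,z)\le Ch^2$ and $G_U(z,z)\le Ch$. By Corollary \ref{cor:lower}, $G_U(\cdot,z)\ge ch^{2-d}$ on $B_h(z)$. If there are at least $C_2h^d$ particles and $C_2$ is large, then \eqref{eq:fill} shows that $z$ is reached except with probability $e^{-h}$. Altogether, after increasing $K$ if necessary, $\mathbf P(z\notin\mathcal J(R))\le R^{-5d}$.

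By \eqref{eq:standing}, we may take $h=C\ell^\kappa$ for every $z$. If $z$ is not exceptional we may take $h=K\ell$. By Borel--Cantelli, almost surely $A_R\setminus B_{R/2}\subset\mathcal J(R)$ for all large $R$. As $\mathcal J(R)$ increases with $R$, this also covers all but a fixed finite set of the vertices in $B_{R/2}$. Those are eventually occupied too. Indeed, $0$ is visited infinitely often as $R\to\infty$, and the neighbors of such a vertex have the same property.
\end{proof}

This proves that $\delta_I(R)\le C\ell^\kappa$.

\subsection{The outer error}

The vertices missed by $A_R$ are so few that, for counting arrivals, the inner error behaves as if it were of order $\ell$.

\begin{lem}\label{lem:arrive}
Almost surely, for all large $R$, all $z\in\Z^d$ with $R-\ell\le|z|\le R+\ell^2$, and all $K\ell\le h\le\ell^2$,
\[
W(z,h)\le C\bigl(\ell+(R+h-\rho)_+\bigr)h^{d-1}.
\]
\end{lem}

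\begin{proof}
Let $R'=R\wedge(\rho-h)$. The set occupied in $D(z,h)$ contains $\mathcal J(R')$, and hence $A_{R'}$ when $R$ is large. We claim that
\begin{equation}\label{eq:missed}
\sum_{B_{R'}\setminus A_{R'}}H\le C\ell h^{d-1}.
\end{equation}
The outer layer of width $C\ell$ is handled by \eqref{eq:sums}. The other vertices in the sum are exceptional for $R'$ and lie within distance $C\ell^2$ of the sphere of radius $\rho$. Cover this region by balls of radius comparable to $\ell^2$. By Lemma \ref{lem:sparse}, each contains at most $C\ell^d$ exceptional vertices. At distance about $j\ell^2$ from $z$ there are at most $Cj^{d-2}$ such balls, and on them $H\le Cj^{-d}$ by \eqref{eq:Hbounds}. The total contribution is at most $C\ell^d$, which proves \eqref{eq:missed}.

By \eqref{eq:missed}, Proposition \ref{prop:harm} and \eqref{eq:vol},
\[
\mu-\sum_{A_{R'}}H\le C(\ell+R-R')h^{d-1}.
\]
Apply \eqref{eq:up} with $A_0=A_{R'}$ and $\lambda=1/h$. If the constant in the lemma is large, then the probability that $A_{R'}$ is occupied and the bound fails is at most $R^{-5d}$. Borel--Cantelli completes the proof.
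\end{proof}

It remains to show that a small number of particles cannot reach the center of a ball. On $\Z^d$ this is the thin tentacle lemma of \cite{JLS1}. We absorb the particles shell by shell as in \cite{DLYY}, skipping the shells that contain exceptional vertices.

Let $h=\lceil K'\ell\rceil$, where $K'\ge K$ is large, and let $\rho=R+h$. If $\cI(|B_R|)\not\subset B_\rho$, then IDLA in $B_\rho$ freezes a particle at some $z$ with $\lfloor|z|\rfloor=\rho$. Fix such a $z$, and first run IDLA in $D(z,h)$. By Lemma \ref{lem:arrive}, we may assume that at most $n_0=C\ell h^{d-1}$ particles are frozen in $B_h(z)$. We release those that are in $B_\rho$, in stages. Put
\[
n_j=(3/4)^jn_0,\qquad k_j=(n_j/\epsilon_0)^{1/d},\qquad a_0=h-1 .
\]

At the start of stage $j$ there are at most $n_j$ active particles, and no particle has visited $\bb_{a_j}(z)$. Choose $b_j\le a_j-k_j-1$, within one of the largest possible value, such that no exceptional vertex $y$ has $b_j-1\le|y-z|<b_j$. Put $a_{j+1}=b_j-k_j-4$. Run the active particles one at a time until they settle, leave $B_\rho$, or enter $\bb_{a_{j+1}+1}(z)$. Only those of the last kind remain active.

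Suppose $n_j>C_3\ell$. A particle that remains active passes through a vertex $y$ with $b_j-1\le|y-z|<b_j$, and then leaves $\bb_{k_j}(y)$ through occupied vertices. At most $n_j$ vertices of $\bb_{a_j}(z)$ are occupied, and $k_j\ge C\cR(y)$. By Lemma \ref{lem:lmp}, each particle remains active with conditional probability at most $1/2$. So at most $n_{j+1}$ remain active, except with probability $e^{-cn_j}\le R^{-5d}$, if $C_3$ is large.

Stop at the first $j$ with $n_j\le C_3\ell$. By Lemma \ref{lem:sparse}, the radii that we skipped have total length at most $C\ell$. Therefore
\[
a_0-a_j\le C\sum_ik_i+C\ell\le C(\ell h^{d-1})^{1/d}+C\ell\le h/2
\]
if $K'$ is large. To reach $z$, a particle would have to follow an occupied path of length at least $h/2-3$ inside $\bb_{a_j}(z)$. The remaining $C_3\ell$ particles cannot form such a path when $K'$ is large. Summing over $j$ and $z$ and applying Borel--Cantelli, we conclude that almost surely $\delta_O(R)\le C\ell$ for all large $R$.

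\section{Lower bounds}\label{sec:lower}

\subsection{The inner error}

We make precise the example from the introduction. Let $\Lambda$ be a lattice cube of side $\lceil(\epsilon_1\ell)^{1/(d-1)}\rceil$. Attach to the middle vertex $y$ of one face a straight outward path of length $\lceil\epsilon_1\ell\rceil$. Let $S$ be the union of the cube and the path, and let $S^+$ be the set of vertices at $\ell^\infty$-distance one from $S$. We say that there is a \emph{trap} at $y$ if the following hold.
\begin{itemize}
\item The edges of the path, the edges within the boundary layer of $\Lambda$, and the edges within $S^+$ are open.
\item Exactly one edge leaving $S$ is open, namely the one continuing the path.
\item At least $\theta|\Lambda|/2$ vertices of $\Lambda$ are connected to $y$ within $\Lambda$.
\item $S^+$ is connected to distance $\ell^2$ from $y$.
\end{itemize}

The first two conditions prescribe at most $C\epsilon_1\ell$ edges. Given them, the last two are independent, and have probability at least $\theta/2$ and $\theta$, because each vertex is connected to the boundary of any finite set containing it with probability at least $\theta$. Fix $\epsilon_1$ so that a trap has probability at least $R^{-1/4}$.

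Let $h=\lceil\epsilon\ell^\kappa\rceil$. The shell $R-2h\le|y|\le R-h$ contains at least $R^{1/2}$ locations with disjoint $2\ell^2$-neighborhoods. So almost surely, for all large $R$, there is a trap at one of them. By \eqref{eq:standing}, its vertex $y$ is in $\Gamma$. Fix such an environment and such a $y$.

Let $\rho=R+\lceil C\ell\rceil$, so that no particle leaves $B_\rho$ when $R$ is large. Let $G=G_{B_\rho}(\cdot,y)$. The resistance of the path gives $G(y)\ge\epsilon_1\ell$. We claim that
\begin{equation}\label{eq:Gtrap}
\max_{|x-y|\ge h}G(x)\le Ch^{2-d},
\end{equation}
with $C$ independent of $\epsilon$. The maximum is attained at an $x$ with $|x-y|<h+1$. Put $U=B_{100h}(y)$. By Proposition \ref{prop:hit}, the walk from $x$ leaves $B_\rho$ before leaving $U$ with probability at least $c$. Hence $G(x)\le G_U(x,y)+(1-c)G(x)$. Since $\ell\log h=o(h)$, Corollary \ref{cor:mvi} applies to $G_U(\cdot,y)$ on $B_{h/2}(x)$. Together with the first bound in Lemma \ref{lem:green}, it gives $G_U(x,y)\le Ch^{2-d}$, and \eqref{eq:Gtrap} follows.

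Take $z\in\Z^d$ with $\lfloor|z|\rfloor=\rho$ within bounded distance of $\rho y/|y|$, and run IDLA in $D(z,5h)$. By Lemma \ref{lem:arrive}, at most $Ch^d$ particles are frozen in $B_{5h}(z)$, and they are at distance at least $h$ from $y$. Release them. Each reaches $y$ before leaving $B_\rho$ with conditional probability at most $Ch^{2-d}/(\epsilon_1\ell)$. So the number that reach $y$ is dominated by a binomial variable with mean at most
\[
Ch^2/(\epsilon_1\ell)\le C\epsilon^2\epsilon_1^{-1}\ell^{d/(d-1)}.
\]
For small $\epsilon$ this is less than $\theta|\Lambda|/8$. The probability that $\theta|\Lambda|/2$ particles reach $y$ is then at most $\exp(-c\ell^{d/(d-1)})$, which is summable in $R$. Thus almost surely, for all large $R$, some vertex of $\Gamma\cap\Lambda$ is unoccupied. This proves that $\delta_I(R)\ge c\ell^\kappa$.

\subsection{The outer error}

Here we use a dead end that fills quickly because it narrows. We choose, in this order, a large $M$, a large integer $k$, and a small $\epsilon$. Put
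\[
w=\lceil\epsilon\ell\rceil,\qquad h=\lceil\sqrt k\,w\rceil,\qquad\rho=R-\lceil Mh\rceil .
\]
The constants $c,C$ below do not depend on $M$ or $k$. We take $\epsilon$ small enough that $Mh\le\ell/2$.

\emph{Patches.} Count the $\ell^2$-large vertices in $\bb_R\setminus\bb_\rho$. Their indicators have range of dependence $C\ell^2$ and mean at least $\theta$. By the Chernoff bound and \eqref{eq:standing}, almost surely $|B_R|-|B_\rho|\ge n$ for all large $R$, where $n=\lfloor cMhR^{d-1}\rfloor$. Run IDLA in $B_\rho$ until exactly $n$ particles are frozen. This uses at most $|B_R|$ particles, and examines only edges with an endpoint in $\bb_\rho$.

Take a maximal $h/2$-separated set of lattice points $z$ with $\lfloor|z|\rfloor=\rho$. The \emph{patches} $\bb_h(z)$ cover the frozen particles, and there are at most $C(R/h)^{d-1}$ of them. Call a patch \emph{heavy} if it holds at least $cMh^d$ particles, with $c$ so small that the other patches hold at most $n/2$ in total. By Lemma \ref{lem:arrive}, no patch holds more than $C\ell^d$ particles. So at least $R^{d-1}\ell^{-d}$ patches are heavy.

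For each patch choose a signed coordinate vector $e$ with $e\cdot z\ge|z|/\sqrt d$. Choose a tube $F$ in direction $e$, of width depending only on $k$ and larger than $2^k$, whose base is within bounded distance of $z+20he$. The tube and its shell do not touch $\bb_{\rho+1}$. Let $b$ be the shell vertex just behind a corner of the base, let $U=\bb_{40h}(z)\setminus F$, and let $G^F$ be the Green function of $\omega^F$ in $U$. Call the patch \emph{sound} if
\begin{equation}\label{eq:sound}
\sum_xG^F(b,x)\le Ch^2,\quad G^F(b,b)\le Ch^{3/4},\quad G^F(b,x)\ge ch^{2-d}\text{ for all $h$-large }x\in\bb_h(z).
\end{equation}

A patch is sound with probability at least $1-\exp(-c\sqrt h)$. Indeed, with this probability $\cR\le\sqrt h$ on $\bb_{50h}(z)$, and all pairs with center in this ball and radius at least $\sqrt h$ are nice. The first two bounds in \eqref{eq:sound} then follow from Lemmas \ref{lem:iso} and \ref{lem:green}, with $t=C\sqrt h$.

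For the third bound, fix a constant $\delta>0$ so small that the $\delta h$-neighborhood of $F$ has at most $\epsilon_0h^d$ vertices in $\bb_{h+1}(b)$. By Lemma \ref{lem:lmp}, with probability at least $1/2$ the walk from $b$ leaves this neighborhood within $\bb_{h+1}(b)$. It then stands on a vertex of $\Gamma$. Apply Proposition \ref{prop:hit} along a chain of boundedly many balls of radius comparable to $\delta h$, leading first in direction $-e$ and then to $z$, and once more at radius $2h$. This verifies the hypothesis of Corollary \ref{cor:lower}, with $c_1$ independent of $k$, and gives the third bound.

Soundness depends only on the edges within distance $Ch$ of $z$. Split the patches into at most $\ell^{2d}$ classes, within each of which the centers are $\ell^2$-separated. By the Chernoff bound in each class, almost surely at most $R^{d-1}\ell^{-2d}$ patches are unsound when $R$ is large. So some class contains at least $R^{1/2}$ heavy sound patches.

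\emph{Horns.} Use coordinates in which $e$ is the first axis, $b=-e$, and $F$ contains the points $(x_1,x_2,0,\dots,0)$ with $x_1\ge0$ and $0\le x_2<2^k$. The \emph{horn} consists of the edge from $b$ to the origin of these coordinates, together with
\begin{itemize}
\item for $0\le i\le k$, the \emph{rung} $\{x_1=iw,\ 0\le x_2<2^{k-i}\}$;
\item for $1\le i\le k$, the $2^{k-i}$ parallel segments $\{(i-1)w\le x_1\le iw,\ x_2=j\}$, $0\le j<2^{k-i}$, which form \emph{level} $i$.
\end{itemize}
Its tip is $y=kwe$. A patch \emph{carries a horn} if the horn's edges are open, all other edges touching the first $kw+2$ layers of $F$ are closed, and the shell edges alongside these layers and behind the base are open. This prescribes at most $C(k)w$ edges, so it has probability at least $R^{-1/4}$ for small $\epsilon$.

Within a class, these events are independent of each other, of soundness, and of the frozen particles. So almost surely, for all large $R$, at least $R^{1/8}$ heavy sound patches of one class carry a horn.

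Consider such a patch. For large $k$, $\omega$ agrees with $\omega^F$ around $U$, apart from the horn. Let $G$ be the Green function with pole $y$ in the union of $U$ and the horn. The horn is attached only at $b$. So $G=G^F(b,\cdot)$ on $U$, and on the horn $G-G^F(b,b)$ is the Green function killed at $b$. The effective resistance from any vertex of rung $i$ to $b$ is at most
\[
\sum_{j\le i}2^{j-k}w+C(k)\le3\cdot2^{i-k}w .
\]
By the maximum principle, $G-G^F(b,b)\le3\cdot2^{i-k}w$ throughout level $i$, which has at most $2^{k-i+1}w$ vertices. With \eqref{eq:sound}, for large $R$,
\[
\sum_xG(x)\le Ch^2+C(k)\,wh^{3/4}+Ckw^2\le Ch^2 .
\]
On the other hand, the sum of $G$ over the positions of the particles in the patch is at least $cMh^2$. Fix $M$ so that \eqref{eq:fill} applies. There $\mu\ge3$, so when these particles are released, one of them reaches $y$ with probability at least $1/2$.

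These trials use disjoint sets of stacks for different patches of a class. The probability that all $R^{1/8}$ of them fail is summable in $R$. Hence almost surely, for all large $R$, $\cI(|B_R|)$ contains the tip $y$ of some horn. Finally, for large $k$,
\[
|y|\ge\rho+kw/\sqrt d\ge R-\lceil Mh\rceil+c\sqrt k\,h\ge R+h .
\]
So $\delta_O(R)\ge\epsilon\ell$. This completes the proof of Theorem \ref{thm:main}.

\end{document}
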